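\documentclass{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\bF}{\overline{\mathcal F}}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\lo}{\underline h}
\newcommand{\up}{\overline h}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\begin{document}
\title{Large-scale regularity of minimal surfaces in a random medium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider hypersurfaces of least area in a random medium of dimension $n\ge 3$ generated by independent variables. We prove that the surface tension homogenizes at an algebraic rate, in all directions and with no curvature assumption. We then show that De Giorgi's flatness theorem holds above a random scale in every direction where the effective surface tension is smooth and elliptic. The proof uses the two-scale Harnack inequality of De Silva and Savin.

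In an isotropic medium this covers all directions, and for $n\le 7$ no flatness has to be assumed. Further applications concern the height of anchored surfaces and the minimal cuts of first passage percolation.
\end{abstract}

\maketitle

\section{Introduction}

The regularity theory of minimal surfaces rests on a theorem of De Giorgi (see \cite{G}), which can be put in the following form.

\smallskip
{\bf Flatness theorem.} {\it Let $E$ minimize the perimeter in $B_R\subset\R^n$, with $0\in\p E$. If $\p E$ is within distance $\eps R$ of a hyperplane and $\eps\le\eps_0(n)$, then in each smaller ball $B_r$ it is within distance $C\eps (r/R)^{1/2}r$ of a hyperplane.}
\smallskip

Suppose now that the perimeter is replaced by
$$\int_{\p E}f(x,\nu_E)\,d\mathcal H^{n-1},$$
where $f$ is random and varies on the unit scale. The minimizers model interfaces of disordered ferromagnets at zero temperature, and they include the minimal cuts introduced by Kesten \cite{K1}. On the unit scale they are rough. In this paper we ask whether the flatness theorem survives on large scales, with constants independent of $R$.

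For uniformly convex integral functionals such a theory is due to Avellaneda and Lin \cite{AL} (linear periodic case) and to Armstrong and Smart \cite{AS} (random case). For $n=2$ the minimizers are geodesics of first passage percolation. Rates of convergence were then obtained by Kesten \cite{K2} and Alexander \cite{Al}, and straightness estimates by Newman and Piza \cite{NP} and Howard and Newman \cite{HN}; see also \cite{RW} for curves in a random field.

Much less is known for $n\ge3$. The existence of an effective surface tension is proved in \cite{K1,Z,RT,CDSZ}. Bach and Ruf \cite{BR} and Dembin and Garban \cite{DG} bound the fluctuations of the minimal energy around its mean. Estimates on the surfaces are available for a harmonic approximation of the model \cite{DEHP}, and for axis-parallel lattice interfaces at weak disorder in dimension at least four \cite{BGP}. To our knowledge, neither a general rate of convergence of the mean nor a flatness theorem has been obtained. The first is an obstacle to the second, because the homogenization errors must be summed over all scales.

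We prove both. The flatness theorem comes from an idea of De Silva and Savin \cite{DS}: a Harnack inequality needs no equation, only comparison with paraboloids above some small scale and a crude estimate at that scale. They used it, together with the method of \cite{S}, for Almgren's quasi-minimizers (a related strategy for nonlocal surfaces appears in \cite{DSVV}). Our sets are not almost minimal for any smooth functional at any scale. Still, they have the same two-scale structure. Homogenization provides the comparison with paraboloids, and density estimates take over below.

The rate comes from a separate argument. By concentration of measure, the coarse profile of a minimizer can be treated as deterministic. For a deterministic profile, convexity and stationarity allow us to average over translations without increasing the expected energy, and the averaged profile is locally affine. Playing the number of coarse configurations against a concentration bound is familiar from \cite{Al,Z}. Averaging translates is the classical device of convex periodic homogenization \cite{M}.

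We give three applications. In an isotropic medium of dimension $n\le7$ all minimizers obey a large-scale interior estimate, and a Bernstein theorem follows. Surfaces anchored on a hyperplane have height $O(R^{1-\alpha})$, in all directions if the medium is isotropic and in at least one direction in every medium. Finally, we obtain a rate of convergence for Kesten's minimal cuts.

Our exponents are far from optimal. If the medium is not isotropic, the ellipticity of the effective surface tension in the given direction remains a hypothesis of the flatness theorem. The rate does not require it.

Section 2 contains the setting and the statements. The rate is proved in Section 3 and the flatness theorem in Section 4. The applications are collected in Section 5.

\section{Statement of the main results}

Let $n\ge3$ and let $\omega=(\omega_z)_{z\in\Z^n}$ be i.i.d.\ variables with values in a Polish space. A {\it medium} is a Borel function $f(x,p)=f(x,p,\omega)$ such that, for some $\lambda\in(0,1]$ and $r_0\ge1$,
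\begin{itemize}
\item[(i)] $f(x,\cdot)$ is a norm and $\lambda|p|\le f(x,p)\le|p|$;
\item[(ii)] $f(x,\cdot)$ depends only on the $\omega_z$ with $|z-x|\le r_0$;
\item[(iii)] $f(x+y,p,(\omega_z)_z)=f(x,p,(\omega_{z+y})_z)$ for $y\in\Z^n$.
\end{itemize}
It is {\it isotropic} if for each rotation $O$ there is a measure preserving map $T_O$ with $f(Ox,Op,T_O\omega)=f(x,p,\omega)$. An example is $f=\lambda|p|$ on the closed unit balls centered at the points of a Poisson process, and $f=|p|$ elsewhere. Constants depending only on $n,\lambda,r_0$ are called universal. We write $x=(x',x_n)$, and $B'$ denotes balls of $\R^{n-1}$.

For a $BV$ function $u$ and a set $E$ of locally finite perimeter let
$$\F(u,A):=\int_A f(x,Du)=\int_Af\Big(x,\frac{dDu}{d|Du|}\Big)\,d|Du|,\qquad \F(E,A):=\F(\chi_E,A).$$
The functional $\F$ is convex and satisfies the coarea formula, so truncation decreases it. For a Lipschitz function $0\le\zeta\le1$ the product rule gives
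\begin{equation}\label{glue}
\F(\zeta u+(1-\zeta)w,A)\le\int_A\zeta f(x,Du)+\int_A(1-\zeta)f(x,Dw)+\int_A|\nabla\zeta||u-w|.
\end{equation}
All infima below are taken over Borel subsets of $L^1$, of jointly Borel functionals. By the projection theorem they are measurable for the completed probability.

Let $H_\nu:=\{x\cdot\nu<0\}$, $|\nu|=1$. The surface tension at scale $R$ is
\begin{equation}\label{cell}
S_R(\nu):=\frac1{|B'_R|}\inf\{\F(E,\overline B_R):\ E=H_\nu\text{ outside }\overline B_R\}.
\end{equation}

\begin{thm}\label{rate}
There are a deterministic norm $\sigma$, with $\lambda|p|\le\sigma(p)\le|p|$, and a random variable $R_*\ge1$, with $\mathbb P(R_*>t)\le Ce^{-c\sqrt t}$, such that
$$\sup_{|\nu|=1}|S_R(\nu)-\sigma(\nu)|\le CR^{-\frac1{40n}}\qquad\text{for all integers }R\ge R_*.$$
The constants $c,C$ are universal.
\end{thm}

Since $0\le S_R\le 1$, the same rate holds for $\E S_R(\nu)$. In an isotropic medium the law of $S_R(\nu)$ does not depend on $\nu$, hence $\sigma$ is a multiple of the Euclidean norm.

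We call $E$ a {\it minimizer} in an open set if $\F(E,U)\le\F(F,U)$ whenever $E\triangle F\Subset U$ and $U$ is open and compactly contained in that set. By the coarea formula $\chi_E$ is then minimal among $BV$ functions as well. We represent $E$ by the open set of points near which it has full measure.

\begin{defn}
A set $E$ is {\it $\eps$-flat} in $B_r(x_0)$ in the direction $\nu$ if, inside this ball,
$$\{(x-x_0)\cdot\nu<-\eps r\}\subset E\subset\{(x-x_0)\cdot\nu\le\eps r\}.$$
A unit vector $\nu$ is {\it elliptic} if $\sigma$ is $C^2$ near $\nu$ and $D^2\sigma(\nu)$ has rank $n-1$.
\end{defn}

The elliptic directions form an open subset of the sphere. From now on
$$\alpha:=\frac1{40n(3n+2)}.$$

\begin{thm}\label{main}
Let $\Sigma$ be a compact set of elliptic directions. There are $\eps_0,C>0$, depending on $n,\lambda,r_0,\sigma,\Sigma$, for which the following holds almost surely. Let $E$ be a minimizer in $B_R(x_0)$, with $x_0\in\p E$, which is $\eps$-flat there in a direction $\nu\in\Sigma$, with $\eps\le\eps_0$. Then for
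$$\max\{R_*,|x_0|\}\le r\le R$$
the set $E$ is $C\big(\eps(r/R)^{1/2}+r^{-\alpha}\big)$-flat in $B_r(x_0)$, in a direction $\nu_r$ which satisfies $|\nu_r-\nu|\le C(\eps+r^{-\alpha})$.
\end{thm}

The proof passes through two deterministic classes of sets. Fix a smooth radial mollifier $\phi$ supported in $B_1$. We write $u^t:=u*\phi_t$ and $\bF(u,A):=\int_A\sigma(Du)$.

\begin{defn}\label{D}
An open set $E\subset B_4$ belongs to $\mathcal D$ if, whenever $B_{2r}(x)\subset B_4$, we have $P(E,B_r(x))\le Cr^{n-1}$ and
$$|E\cap B_r(x)|\ge cr^n\ \text{ if }x\in\overline E,\qquad |B_r(x)\setminus E|\ge cr^n\ \text{ if }x\notin E.$$
\end{defn}

A minimizer satisfies $\lambda P(E,U)\le P(F,U)$ for all competitors $F$. The usual comparison with $E\setminus B_r(x)$ and $E\cup B_r(x)$ (see \cite{G}) gives these density estimates at all scales, with universal $c,C$. We fix these constants in Definition \ref{D}.

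\begin{defn}\label{M}
A set $E\subset B_4$ belongs to $\mathcal M(\delta)$, $0<\delta\le 1/4$, if for some $t\in(0,\delta]$ the function $v=\chi_E^t$ satisfies
$$\bF(v,B_2)\le\bF(w,B_2)+\delta$$
for every Lipschitz $0\le w\le1$ such that $w-v$ has compact support in $B_2$.
\end{defn}

Theorem \ref{main} is obtained by combining the next two statements.

\begin{prop}\label{class}
Let $R\ge R_*$ be an integer and $|x_0|\le R$. If $E$ is a minimizer in $B_{4R}(x_0)$, then in $B_4$
$$R^{-1}(E-x_0)\in\mathcal D\cap\mathcal M\big(CR^{-\frac1{40n}}\big).$$
\end{prop}

\begin{prop}\label{imp}
Let $\Sigma$ be a compact set of elliptic directions. There are $\bar\eps,C>0$ and $\eta\le1/4$, with $1/\eta$ an integer, such that the following holds. Let $E\in\mathcal D\cap\mathcal M(\eps^{3n+2})$, $0\in\p E$, be $\eps$-flat in $B_4$ in a direction $\nu\in\Sigma$, with $\eps\le\bar\eps$. Then $E$ is $\eta^{1/2}\eps$-flat in $B_{4\eta}$ in a direction $\nu'$ with $|\nu'-\nu|\le C\eps$.
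\end{prop}

We use two results from the literature. The first is McDiarmid's inequality \cite{Mc}. If $X$ is a function of $N$ independent variables, and a change in any one of them changes $X$ by at most $b$, then
\begin{equation}\label{mcd}
\mathbb P(|X-\E X|\ge t)\le2\exp\big(-2t^2/(Nb^2)\big).
\end{equation}
The second is the following case of \cite[Theorem 2.4]{DS}.

\begin{thm}[De Silva--Savin]\label{QH}
Given $\Lambda$ large, there are $c_0,\bar C>0$ and $C_0\ge1$, depending on $n$ and $\Lambda$, with this property. Let $r\le c_0$ and let $u\ge0$ be continuous in $B_1'$, with $u\le1$ at some point of $B'_{1/2}$. Suppose that:
\begin{itemize}
\item[(a)] in no ball $B'_r(y_0)\subset B'_1$ is $u$ touched from below at $y_0$ by $sP(y-y_0)$, where $s\in[1,C_0]$ and
$$P(y)=\tfrac\Lambda2(y\cdot e)^2-\tfrac12|y|^2+b\cdot y+b_0,\qquad |e|=1,\quad |b|,|b_0|\le1;$$
\item[(b)] if $u(y_0)\le C_0$ and $B'_{2\bar Cr}(y_0)\subset B_1'$, then $u\le2C_0$ in $B'_{\bar Cr}(y_0)$.
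\end{itemize}
Then $|\{u\le4C_0\}\cap B'_{1/2}|\ge\frac34|B'_{1/2}|$.
\end{thm}

\section{Proof of Theorem \ref{rate} and Proposition \ref{class}}

For an open cube $Q$ with vertices in $\Z^n$ and $p\in\R^n$, let
$$J(Q,p):=\frac1{|Q|}\inf\{\F(u,Q):\ u-p\cdot x\text{ has compact support in }Q\},$$
and $\sigma_j(p):=\E J((0,j)^n,p)$. By truncation we may restrict to competitors whose values lie in the range of $p\cdot x$ on $\overline Q$. Both $J(Q,\cdot)$ and $\sigma_j$ are norms between $\lambda|p|$ and $|p|$. Packing a cube of side $L$ with cubes of side $j$ gives $\sigma_L(p)\le\sigma_j(p)+C|p|j/L$. Hence
$$\sigma:=\lim_{j\to\infty}\sigma_j=\inf_j\sigma_j$$
exists and is a norm.

In this section $R$ is an integer larger than a universal constant, and
$$\beta:=\frac1{20n},\qquad\delta:=R^{-\beta},\qquad k:=\lceil R^{1-5\beta}\rceil,\qquad s:=\frac kR\in[\delta^5,2\delta^5].$$
We rescale by $R$ and work in $\Omega:=(-7,7)^n$ with $\F_R(u,A):=\int_Af(Rx,Du)$. For an open set $U$ we put
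$$U_{-t}:=\{\dist(\cdot,U^c)>t\},\qquad U_{+t}:=\{\dist(\cdot,U)<t\}.$$
The open cubes of the grid $s\Z^n$ are called {\it cells}. Given $0\le w\le1$ and a cell $Q$, let $l_Q$ be the first order Taylor polynomial of $w^\delta$ at the center of $Q$, and $p_Q:=\nabla l_Q$. Since $|\nabla w^\delta|\le C\delta^{-1}$ and $|D^2w^\delta|\le C\delta^{-2}$,
\begin{equation}\label{taylor}
|p_Q|\le C\delta^{-1},\qquad|\nabla w^\delta-p_Q|\le C\delta^3,\qquad|w^\delta-l_Q|\le C\delta^8\qquad\text{in }Q.
\end{equation}

The main point is a lower bound for the energy at scale $R$ in terms of the norm $\sigma_k$ of the much smaller scale $k$.

\begin{lem}\label{lower}
With probability at least $1-e^{-\sqrt R}$, for all open $U\subset\Omega$ and all $u\in BV(U)$ with $0\le u\le1$,
\begin{equation}\label{L}
\int_{U_{-4\delta}}\sigma_k(\nabla u^\delta)\,dx\le\F_R(u,U)+C\delta.
\end{equation}
\end{lem}

\begin{proof}
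Let $K:=\delta^{-7}$ and $\rho:=\delta^9$. For $V$ open and $v\in L^1(V)$ define
$$m(v,V):=\inf_{w\in BV(V)}\big\{\F_R(w,V)+K\|w-v\|_{L^1(V)}\big\}.$$
As a function of $v$, it is convex and $K$-Lipschitz in $L^1(V)$. As a function of $V$, it is increasing and superadditive on disjoint open sets.

A {\it profile} is a deterministic pair $(v,V)$ of the following kind. The set $V\subset\Omega$ is the interior of a union of closed cubes of the grid $\rho\Z^n$. The function $v$ is constant on each of these cubes, with values in $\rho\Z\cap[0,1]$, and vanishes outside $V$. Since $\rho^{-n}=R^{9/20}$, the number of profiles is at most
$$\exp(C\rho^{-n}|\log\rho|)\le e^{\sqrt R}.$$

{\it Step 1.} We claim that each profile satisfies
\begin{equation}\label{mean}
\E\, m(v,V)\ge\int_{V_{-3\delta}}\sigma_k(\nabla v^\delta)\,dx-C\delta.
\end{equation}
Let $y\in R^{-1}\Z^n$, $|y|\le2\delta$. Then $V_{-2\delta}\subset V+y$, and by stationarity
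$$\E\, m(v(\cdot-y),V_{-2\delta})\le\E\, m(v(\cdot-y),V+y)=\E\, m(v,V).$$
Let $c_y$ be the integral of $\phi_\delta$ over $y+[0,1/R)^n$, and $\tilde v:=\sum_yc_y\,v(\cdot-y)$. By convexity $\E\, m(\tilde v,V_{-2\delta})\le\E\, m(v,V)$. As $|Dv|(\R^n)\le C/\rho$, we have
$$K\|\tilde v-v^\delta\|_{L^1}\le CK/(R\rho)\le C\delta.$$
Therefore
\begin{equation}\label{avg}
\E\, m(v^\delta,V_{-2\delta})\le\E\, m(v,V)+C\delta.
\end{equation}

Let $Q\subset V_{-2\delta}$ be a cell, and let $l_Q,p_Q$ be associated with $v^\delta$. Put
$$\zeta:=\min\{1,(K\dist(\cdot,\p Q)-1)_+\}.$$
For $w\in BV(Q)$ the function $\zeta w+(1-\zeta)l_Q$ equals $l_Q$ near $\p Q$. Moreover $|\nabla\zeta|\le K$, and $\{\zeta<1\}$ fills a fraction at most $C/(Ks)\le C\delta^2$ of $Q$. By \eqref{glue} and \eqref{taylor},
$$|Q|\,J(RQ,p_Q)\le\F_R(w,Q)+K\|w-l_Q\|_{L^1(Q)}+C\delta|Q|.$$
We minimize in $w$ and use \eqref{taylor} again to get
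$$|Q|\,J(RQ,p_Q)\le m(v^\delta,Q)+C\delta|Q|.$$
The expectation of the left side is $|Q|\sigma_k(p_Q)\ge\int_Q\sigma_k(\nabla v^\delta)-C\delta|Q|$. The cells contained in $V_{-2\delta}$ cover $V_{-3\delta}$ up to a null set. Summing over them and using \eqref{avg}, we obtain \eqref{mean}.

{\it Step 2.} Fix a profile. In the definition of $m(v,V)$ we may take $0\le w\le1$. A change of $\omega_z$ modifies $f(Rx,\cdot)$ only in the closed ball of radius $r_0/R$ about $z/R$. Let $\zeta$ be a cutoff equal to $1$ near this ball, supported in the concentric ball of radius $(r_0+2)/R$, with $|\nabla\zeta|\le R$. The energy of $(1-\zeta)w$ does not depend on $\omega_z$. Passing from $w$ to $(1-\zeta)w$ costs at most $CR^{1-n}+CKR^{-n}\le CR^{1-n}$.

So $m(v,V)$ depends on at most $CR^n$ variables, each with influence at most $CR^{1-n}$. By \eqref{mcd} and $n\ge3$,
$$\mathbb P\big(m(v,V)\le\E\, m(v,V)-\delta\big)\le2\exp(-c\delta^2R^{n-2})\le2\exp(-cR^{1-2\beta}).$$
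With probability at least $1-e^{-\sqrt R}$ this happens for no profile. We work on this event.

{\it Step 3.} Let $u,U$ be as in the statement. The left side of \eqref{L} is at most $C/\delta$, so we may assume $|Du|(U)\le C/\delta$. Let $V\supset U_{-\delta}$ be formed by the closed cubes of the grid $\rho\Z^n$ that lie in $U$. On each of them let $v$ be the mean of $u$, rounded down to $\rho\Z$. Then $(v,V)$ is a profile, and by the Poincar\'e inequality
$$\|u-v\|_{L^1(V)}\le C\rho/\delta=C\delta^8.$$
Consequently
$$\F_R(u,U)\ge m(u,V)\ge m(v,V)-C\delta\ge\int_{V_{-3\delta}}\sigma_k(\nabla v^\delta)\,dx-C\delta.$$
Since $U_{-4\delta}\subset V_{-3\delta}$ and $\|\nabla u^\delta-\nabla v^\delta\|_{L^1(V_{-3\delta})}\le C\delta^7$, this proves \eqref{L}.
\end{proof}

\begin{lem}\label{bias}
For all $j\ge1$ we have $\sigma(p)\le\sigma_j(p)\le\sigma(p)+Cj^{-\beta}|p|$.
\end{lem}

\begin{proof}
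Let $|p|=1$, $Q=(0,1)^n$ and $U=(-6\delta,1+6\delta)^n$. Take $u$ with $u-p\cdot x$ compactly supported in $Q$, and extend it by $p\cdot x$. After truncation $|u|\le2n$ in $U$. On the event of Lemma \ref{lower} we apply \eqref{L} to $(u+2n)/(4n)$. Since $u^\delta=p\cdot x$ near the boundary of $U_{-4\delta}\supset Q$, Jensen's inequality gives
$$\sigma_k(p)\le\int_{U_{-4\delta}}\sigma_k(\nabla u^\delta)\,dx\le\F_R(u,Q)+C\delta.$$
Thus $J(RQ,p)\ge\sigma_k(p)-C\delta$ on this event. Taking expectations,
$$\sigma_k(p)\le\sigma_R(p)+CR^{-\beta},\qquad k=\lceil R^{1-5\beta}\rceil.$$
Every large integer $k$ arises in this way from some $R\ge2k$. Starting from a large $j_0=j$, we find integers $j_{i+1}\ge2j_i$ with $\sigma_{j_i}(p)\le\sigma_{j_{i+1}}(p)+Cj_{i+1}^{-\beta}$. The sum of these inequalities is the upper bound. For bounded $j$ it is trivial.
\end{proof}

Next we prove the matching upper bound for the energy.

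\begin{lem}\label{upper}
With probability at least $1-e^{-\sqrt R}$ the following holds. For each $w\in BV_{loc}(\R^n)$ with $0\le w\le1$ there is $u\in BV(B_6)$ such that $|u-w^\delta|\le\delta$ and
\begin{equation}\label{U}
\F_R(u,U)\le(1+C\sqrt\delta)\,\bF(w,U_{+2\delta})+C\delta\qquad\text{for all open }U\subset B_6.
\end{equation}
\end{lem}

\begin{proof}
Let $Q\subset\Omega$ be a cell and $|p|=1$. The competitors for $J(RQ,p)$ may be taken within distance $Ck$ of $p\cdot x$ in the uniform norm. By \eqref{glue}, we can make such a competitor equal to $p\cdot x$ near $\overline B_{r_0}(z)$ at a cost $Ck$. So $k^nJ(RQ,p)$ depends on at most $Ck^n$ variables, each with influence at most $Ck$. By \eqref{mcd},
$$\mathbb P\big(J(RQ,p)\ge\sigma_k(p)+\delta\big)\le2\exp(-c\delta^2k^{n-2})\le2\exp(-cR^{1-7\beta}).$$
We take a union bound over the cells and over a $\delta$-net of the sphere, and use Lemma \ref{bias} with $k^{-\beta}\le\sqrt\delta$. With the stated probability,
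$$J(RQ,p)\le(1+C\sqrt\delta)\sigma(p)\qquad\text{for all cells }Q\subset\Omega\text{ and all }p.$$

Given $w$, let $l_Q,p_Q$ be as in \eqref{taylor}. Choose $u_Q$ with $u_Q-l_Q$ compactly supported in $Q$, with $|u_Q-l_Q|\le Cs|p_Q|\le\delta$, and with
$$\F_R(u_Q,Q)\le|Q|\big((1+C\sqrt\delta)\sigma(p_Q)+\delta\big).$$
Set $u:=w^\delta+u_Q-l_Q$ in each cell $Q$. Then $Du$ does not charge the faces of the cells, and by \eqref{taylor}
$$\F_R(u,Q)\le(1+C\sqrt\delta)\bF(w^\delta,Q)+C\delta|Q|.$$
Now sum over the cells that meet $U$, and use $\bF(w^\delta,U_{+\delta})\le\bF(w,U_{+2\delta})$, which holds by convexity.
\end{proof}

Let $R_*$ be the least integer, above a large universal constant, such that the conclusions of Lemmas \ref{lower} and \ref{upper} hold for all integers $R\ge R_*$. Then $\mathbb P(R_*>t)\le Ce^{-c\sqrt t}$. Since $\sigma\le\sigma_k$, the left side of \eqref{L} may be replaced by $\bF(u^\delta,U_{-4\delta})$. Note that $\sqrt\delta=R^{-1/(40n)}$.

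\begin{proof}[Proof of Theorem \ref{rate}]
Let $E=H_\nu$ outside $\overline B_1$, and put $v=\chi_E^\delta$, $V=B_{1+2\delta}$. By \eqref{L} with $U=B_{1+6\delta}$,
\begin{equation}\label{c1}
\bF(v,V)\le\F_R(E,\overline B_1)+C\delta.
\end{equation}
Near $\p V$ we have $v=\chi_{H_\nu}^\delta$, so
\begin{equation}\label{c2}
-\int_V\nabla v\,dx=-\int_V\nabla\chi_{H_\nu}^\delta\,dx=(|B_1'|+O(\delta))\,\nu.
\end{equation}
By Jensen's inequality, $S_R(\nu)\ge\sigma(\nu)-C\delta$.

For the other bound apply Lemma \ref{upper} to $w=\chi_{H_\nu}$. It gives $u$ with
$$\|u-w\|_{L^1(B_1)}\le C\delta,\qquad \F_R(u,B_1)\le|B_1'|\sigma(\nu)+C\sqrt\delta.$$
With $\zeta=\min\{1,(1-|x|)_+/\sqrt\delta\}$, inequality \eqref{glue} yields
$$\F_R(\zeta u+(1-\zeta)w,\overline B_1)\le|B_1'|\sigma(\nu)+C\sqrt\delta.$$
By the coarea formula, some superlevel set at a level in $(0,1)$ satisfies the same bound. This set equals $H_\nu$ outside $\overline B_1$.
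\end{proof}

\begin{proof}[Proof of Proposition \ref{class}]
We rescale by $R$, and in this proof all balls are centered at $x_0/R\in\overline B_1(0)$. We already know that $E\in\mathcal D$. Hence $v:=\chi_E^\delta$ satisfies
$$|Dv|(B_{7/2})\le C,\qquad \|v-\chi_E\|_{L^1(B_{7/2})}\le C\delta.$$

Let $w$ be a competitor as in Definition \ref{M}, extended by $v$ to $B_{7/2}$ and by $0$ beyond. We may assume $\bF(w,B_2)\le\bF(v,B_2)$, so that $|Dw|(B_{7/2})\le C$. The function $u$ of Lemma \ref{upper} then satisfies $\|u-\chi_E\|_{L^1(B_3\setminus B_2)}\le C\delta$.

Let $\zeta=\int_2^3\chi_{B_t}\,dt$ and compare $\chi_E$ with $\zeta u+(1-\zeta)\chi_E$. Minimality and \eqref{glue} give
$$\int_2^3\F_R(E,B_t)\,dt\le\int_2^3\F_R(u,B_t)\,dt+C\delta.$$
By \eqref{L} and \eqref{U},
$$\int_2^3\bF(v,B_{t-4\delta})\,dt\le\int_2^3\bF(w,B_{t+2\delta})\,dt+C\sqrt\delta.$$
The integrands are bounded, so replacing both radii by $t$ costs at most $C\delta$. For $t\in[2,3]$ the difference $\bF(v,B_t)-\bF(w,B_t)$ does not depend on $t$. Therefore $\bF(v,B_2)\le\bF(w,B_2)+C\sqrt\delta$.
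\end{proof}

\section{Proof of Proposition \ref{imp} and Theorem \ref{main}}

In this section constants may also depend on $\sigma$ and $\Sigma$. Given $\nu\in\Sigma$, we choose coordinates with $\nu=e_n$ and set $G(p):=\sigma(-p,1)$, $p\in\R^{n-1}$. There are $\theta,q_0\in(0,1/2)$, independent of $\nu$, such that
\begin{equation}\label{ell}
\theta I\le D^2G(p)\le\theta^{-1}I\qquad\text{for }|p|\le q_0.
\end{equation}

Let $\xi_0:=\nabla\sigma(e_n)$ and $e(p):=\sigma(p)-\xi_0\cdot p$ for $p\in\R^n$. This function is convex and one-homogeneous, $e(e_n)=0$, and
\begin{equation}\label{curv}
c\,(|p|-p_n)\le e(p)\le2|p|.
\end{equation}
Indeed, \eqref{ell} and convexity give $e(-q,1)\ge c\min\{|q|^2,|q|\}$, which is the lower bound for $p_n\ge0$. For $p_n<0$ we combine the inequalities $e(p)\ge e(p',0)\ge c|p'|$ and $e(p)\ge2\lambda|p_n|-2|p'|$.

In the next three lemmas $a>0$ is small and
\begin{equation}\label{hyp}
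E\in\mathcal D\cap\mathcal M(\delta),\qquad\delta\le a^{3n+2},\qquad\{x_n<-a\}\cap B_4\subset E\subset\{x_n\le a\}.
\end{equation}
We denote by $v=\chi_E^t$, $t\le\delta$, the function of Definition \ref{M}. Let $\mathcal C:=B_1'\times(-1,1)$, and define for $x'\in B_1'$ the envelopes
$$\lo(x'):=\min_{y\in\overline{\mathcal C}\setminus E}\big(y_n+|x'-y'|\big),\qquad\up(x'):=\max_{y\in\overline{\mathcal C}\cap\overline E}\big(y_n-|x'-y'|\big).$$
They are $1$-Lipschitz and $-a\le\lo\le\up\le a$. Points of $\mathcal C$ strictly below $\lo$ lie in $E$, and points strictly above $\up$ lie outside $\overline E$.

The density estimates give $|\p E\cap B_4|=0$, and $\sigma$ is even. Hence replacing $E$ by $-(B_4\setminus\overline E)$ preserves \eqref{hyp}, and it turns $\lo(x')$ into $-\up(-x')$. So each statement about $\lo$ has a counterpart for $\up$.

We first show that $\lo$ obeys the comparison principle above a small scale. The calibration argument is modeled on \cite[Section 5]{DS}.

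\begin{lem}\label{comp}
Let a quadratic polynomial $\varphi$ touch $\lo$ from below at $x_0'$ in the ball $B'_\rho(x_0')\subset B'_{1/2}$. Suppose that for some $0<\gamma\le q\le q_0$ we have $|\nabla\varphi|\le q/2$ in this ball and
$$\tr\big(D^2G(p)D^2\varphi\big)\ge\gamma\qquad\text{for }|p|\le q.$$
Then $\gamma^{n+1}\rho^{2n}\le C\delta$.
\end{lem}

\begin{proof}
Let $y$ attain the minimum that defines $\lo(x_0')$. The cone $y_n+|x'-y'|$ touches $\varphi$ from above at $x_0'$, and $|\nabla\varphi|<1$, so $y'=x_0'$. Thus $x_0:=(x_0',\varphi(x_0'))\notin E$.

Put $c_1:=\theta/(4n)$, $b:=c_1\gamma\rho^2/32$, and
$$\psi(x'):=\varphi(x')+c_1\gamma\big(\rho^2/8-|x'-x_0'|^2\big).$$
If $b\le2\delta$ there is nothing to prove, so assume $t\le\delta<b/2$. In $B'_\rho(x_0')$ we have $|\nabla\psi|\le q$. The $C^1$ vector field $\xi:=\nabla\sigma(-\nabla\psi,1)$ depends only on $x'$ and satisfies
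$$\operatorname{div}\xi=-\tr\big(D^2G(\nabla\psi)D^2\psi\big)\le-\gamma/2.$$

In the cylinder $Z:=B'_{\rho/2}(x_0')\times(-1,1)$ let
$$g:=\min\{1,(\psi(x')-x_n)_+/b\}.$$
We check that $(g-v)_+$ has compact support in $Z$. Near the top $g=0$, and near the bottom $v=1$. Near the lateral boundary $\psi\le\varphi-3b$. If $g(x)>0$ there, then $B_t(x)$ lies strictly below the graph of $\varphi$, so $v(x)=1$.

Therefore $w:=v+(g-v)_+\chi_Z$ is a competitor. The vector $-\nabla g$ is a nonnegative multiple of $(-\nabla\psi,1)$, so $\sigma(\nabla g)=-\xi\cdot\nabla g$, while $\sigma(\nabla v)\ge-\xi\cdot\nabla v$. It follows that
$$-\delta\le\bF(w,B_2)-\bF(v,B_2)\le-\int_Z\xi\cdot\nabla(g-v)_+\le-\frac\gamma2\int_Z(g-v)_+.$$
Since $\psi(x_0')=\varphi(x_0')+4b$, we have $g=1$ in $B_b(x_0)$. By the density estimate,
$$\int_Z(g-v)_+\ge\int_{B_b(x_0)}(1-v)\ge|B_{b/2}(x_0)\setminus E|\ge cb^n.$$
Hence $\gamma b^n\le C\delta$.
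\end{proof}

Next, the two envelopes are close on most of the base.

\begin{lem}\label{sheet}
For $0<\tau\le1$ we have $|\{\up-\lo\ge\tau a\}\cap B'_{1/2}|\le C\tau^{-n}\sqrt a$.
\end{lem}

\begin{proof}
Let $g:=\min\{1,(-x_n)_+/a\}$, and let $\zeta(x')$ be a cutoff supported in $B_1'$ and equal to $1$ on $B'_{3/4}$. In $\mathcal C$ we have $g=v$ for $|x_n|\ge2a$, so $w:=\zeta g+(1-\zeta)v$ is a competitor. Since $\int\xi_0\cdot\nabla(w-v)=0$,
$$\int_{\mathcal C}e(-\nabla v)\le\int_{\mathcal C}e(-\nabla w)+\delta.$$
We use the convexity of $e$, the identity $e(-\nabla g)=0$ and \eqref{curv}. In $\mathcal C':=B'_{3/4}\times(-1,1)$ they give
$$c\int_{\mathcal C'}(|\nabla v|+\p_nv)\le\int_{\mathcal C}\zeta\,e(-\nabla v)\le2\int_{\mathcal C}|\nabla\zeta||g-v|+\delta\le Ca.$$
Let $\nabla'$ denote the gradient in $x'$. We have
\begin{equation}\label{tilt}
|\nabla'v|^2\le2|\nabla v|(|\nabla v|+\p_nv).
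\end{equation}
Also $\int_{\mathcal C}|\nabla v|\le C$ and $\int_{\mathcal C}|v-\chi_E|\le C\delta$, because $E\in\mathcal D$. Hence
\begin{equation}\label{j}
\int_{\mathcal C'}j\le C\sqrt a,\qquad j:=a^{-1}|v-\chi_E|+|\nabla'v|+(\p_nv)_+.
\end{equation}

Let $x'\in B'_{1/2}$ satisfy $\up(x')-\lo(x')\ge\tau a$. There are $y\in\overline E$ and $z\notin E$ with
$$y_n-z_n\ge\tau a+|x'-y'|+|x'-z'|.$$
As $y_n-z_n\le2a$, the sets
$$A^+:=B_{\tau a/4}(y)\cap E,\qquad A^-:=B_{\tau a/4}(z)\setminus E$$
lie in $Z:=B'_{3a}(x')\times(-1,1)$. Each has measure at least $c(\tau a)^n$, and $A^+$ lies entirely above $A^-$.

Let $\bar v(x_n)$ be the mean of $v(\cdot,x_n)$ on $B'_{3a}(x')$. For $x^\pm\in A^\pm$,
$$1=\chi_E(x^+)-\chi_E(x^-)\le|\chi_E(x^+)-\bar v(x^+_n)|+|\chi_E(x^-)-\bar v(x_n^-)|+\int_{-1}^1(\bar v')_+.$$
We average over $x^\pm$ and apply the Poincar\'e inequality on horizontal discs. This gives
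$$1\le C\tau^{-n}a^{1-n}\int_Zj.$$
Integrating over all such $x'$ and using \eqref{j}, we conclude.
\end{proof}

The two lemmas and Theorem \ref{QH} yield a Harnack inequality.

\begin{lem}\label{harnack}
There is $\kappa\in(0,1)$ such that the following holds for $\rho>0$, $0<\tau\le2$ and $a\le a_0(\rho,\tau)$. If
$$m\le\lo\le\up\le m+\tau a\qquad\text{in }B'_\rho(x_0')\subset B'_{1/2},$$
then either $\lo\ge m+\kappa\tau a$ in $B'_{\rho/2}(x_0')$, or $\up\le m+(1-\kappa)\tau a$ in $B'_{\rho/2}(x_0')$.
\end{lem}

\begin{proof}
Fix $\Lambda$ large with $\theta\Lambda\ge1+n/\theta$. Let $c_0,C_0,\bar C$ be given by Theorem \ref{QH}, and put $\kappa:=1/(16C_0)$. Suppose that both alternatives fail, and let
$$u(y):=\frac{\lo(x_0'+\rho y)-m}{\kappa\tau a},\qquad r:=\frac{\kappa\tau a}{\bar C\rho}.$$
Then $u\ge0$ in $B_1'$, and $u\le1$ somewhere in $B'_{1/2}$. For small $a$ we have $r\le c_0$. The Lipschitz constant of $u$ is at most $1/(\bar Cr)$, which gives (b).

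If (a) failed, $\lo$ would be touched from below, in a ball of radius $\rho r=\kappa\tau a/\bar C$, by a quadratic polynomial $\varphi$ with $|\nabla\varphi|\le C(\rho,\tau)a$ in that ball. By \eqref{ell} and the choice of $\Lambda$,
$$\tr\big(D^2G(p)D^2\varphi\big)\ge\kappa\tau a\qquad\text{for }|p|\le q_0.$$
Lemma \ref{comp} would give $(\tau a)^{3n+1}\le C\delta\le Ca^{3n+2}$, which is false for small $a$.

So Theorem \ref{QH} applies, and $\lo\le m+\tau a/4$ on three quarters of $B'_{\rho/2}(x_0')$. By symmetry, $\up\ge m+3\tau a/4$ on three quarters of the same ball. Then $\up-\lo\ge\tau a/2$ on half of it. For small $a$ this contradicts Lemma \ref{sheet}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{imp}]
The constants $\eta$ and $C$, depending only on $n$ and $\theta$, are fixed at the end of the proof. Suppose that the conclusion fails for sets $E_i$, directions $\nu_i\in\Sigma$ and $\eps_i\to0$. Then \eqref{hyp} holds with $a_i=4\eps_i$. Along a subsequence the coordinate frames converge, and the corresponding functions $G_i$ converge in $C^2(\overline B'_{q_0})$ to some $G$.

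Fix $j\ge1$. For large $i$ we can apply Lemma \ref{harnack} $j$ times around each point of $\overline B'_{1/4}$. On the ball of radius $2^{-j-2}$ about that point, $\lo_i/a_i$ and $\up_i/a_i$ then take their values in a common interval of length $2(1-\kappa)^j$. By the Arzel\`a--Ascoli argument, along a subsequence both converge uniformly in $B'_{1/4}$ to the same continuous function $h$, with $|h|\le1$. Since $0\in\p E_i$, we have $\lo_i(0)\le0\le\up_i(0)$, so $h(0)=0$.

We claim that $\tr(D^2G(0)D^2h)=0$ in the viscosity sense. Suppose that a quadratic polynomial $\psi$ with $\tr(D^2G(0)D^2\psi)>0$ touches $h$ strictly from below. For large $i$, a vertical translate of $a_i\psi$ touches $\lo_i$ from below in a ball of fixed radius. Lemma \ref{comp} applies with a fixed small $q$ and with $\gamma=c(\psi)a_i$. It shows that $a_i^{n+1}$ is bounded by a constant multiple of $a_i^{3n+2}$, a contradiction. The opposite inequality follows by symmetry.

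Thus $h$ solves a uniformly elliptic equation with constant coefficients, and
$$|\nabla h(0)|\le C_1,\qquad|h(x')-\nabla h(0)\cdot x'|\le C_1|x'|^2\quad\text{in }B'_{1/8},$$
with $C_1=C_1(n,\theta)$. Choose $\eta\le1/32$, with $1/\eta$ an integer, such that $16C_1\eta^2\le\eta^{3/2}/2$. For large $i$, both envelopes are within $\eta^{3/2}a_i=(\eta^{1/2}\eps_i)(4\eta)$ of $a_i\nabla h(0)\cdot x'$ in $B'_{4\eta}$. So $E_i$ satisfies the conclusion, with $\nu'$ parallel to $(-a_i\nabla h(0),1)$ and $C=4C_1$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{imp} to a compact neighborhood $\Sigma'$ of $\Sigma$ made of elliptic directions. We may assume that $r$ exceeds a large constant and that $r\le\eta R$, since otherwise we can take $\nu_r=\nu$.

Let $R_1$ be the largest power of $1/\eta$ with $4R_1\le R$, and let $R_{i+1}=\eta R_i$. Let $j$ be such that $4R_{j+1}<r\le4R_j$. For $i<j$ we have $R_i\ge r\ge\max\{R_*,|x_0|\}$. By Proposition \ref{class} and the definition of $\alpha$, there is $C_2$ such that
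$$R_i^{-1}(E-x_0)\in\mathcal D\cap\mathcal M\big((C_2R_i^{-\alpha})^{3n+2}\big),\qquad i<j.$$
Define
$$\eps_1:=\max\{\eps/\eta,\ C_2R_1^{-\alpha}\},\qquad\eps_{i+1}:=\max\{\eta^{1/2}\eps_i,\ C_2R_{i+1}^{-\alpha}\}.$$
By induction,
$$\eps_i\le C\eps(R_i/R)^{1/2}+C_2R_i^{-\alpha},\qquad\text{hence}\qquad\sum_{i\le j}\eps_i\le C(\eps+r^{-\alpha}).$$

The set $E$ is $\eps_1$-flat in $B_{4R_1}(x_0)$ in the direction $\nu_1=\nu$. Proposition \ref{imp} shows inductively that it is $\eps_i$-flat in $B_{4R_i}(x_0)$ for $i\le j$, in directions with $|\nu_{i+1}-\nu_i|\le C\eps_i$. Here the bound on the sum guarantees that $\eps_i\le\bar\eps$ and $\nu_i\in\Sigma'$, provided that $\eps_0$ is small and $r$ is large. The case $i=j$ is the assertion.
\end{proof}

\section{Applications}

\subsection{Isotropic media}
In an isotropic medium all directions are elliptic, so Theorem \ref{main} holds with $\Sigma$ the whole sphere and with universal constants. In low dimensions the flatness hypothesis can be dropped.

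\begin{thm}\label{iso}
Let the medium be isotropic and $3\le n\le7$. Almost surely the following statements hold, with a universal constant $C$.
\begin{itemize}
\item[(a)] If $E$ is a minimizer in $B_R(x_0)$, $x_0\in\p E$, and $\max\{R_*,|x_0|\}\le r\le R$, then $E$ is $C((r/R)^{1/2}+r^{-\alpha})$-flat in $B_r(x_0)$ in some direction.
\item[(b)] If $E$ is a minimizer in $\R^n$ and $x_0\in\p E$, there is a unit vector $\nu$ such that
$$|(x-x_0)\cdot\nu|\le C\big(R_*+|x_0|+|x-x_0|\big)^{1-\alpha}\qquad\text{for all }x\in\p E.$$
\end{itemize}
\end{thm}

The Simons cone in a constant medium shows that the restriction $n\le7$ is needed. We do not address the existence of nontrivial minimizers in $\R^n$.

\begin{proof}
We claim that there is a universal $\rho>0$ with this property: each $E\in\mathcal D\cap\mathcal M(\rho)$ with $0\in\p E$ is $\eps_0$-flat in $B_t$ for some $t\in[\rho,1]$.

Otherwise there are counterexamples $E_i$ with $\rho_i\to0$. Along a subsequence, $\chi_{E_i}$ and the mollifications $v_i$ of Definition \ref{M} converge in $L^1(B_2)$ to some $\chi_F$. Let $\zeta$ be a cutoff supported in $B_2$, and let $0\le g\le1$ be smooth. We test with $\zeta g+(1-\zeta)v_i$ and pass to the limit. Since $\sigma$ is a multiple of $|\cdot|$, we get
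$$\int\zeta|D\chi_F|\le\int\zeta|\nabla g|+\int|\nabla\zeta||g-\chi_F|.$$
Given $F'$ with $F'\triangle F\Subset B_2$, take $\zeta=1$ near the closure of $F'\triangle F$ and let $g$ tend to $\chi_{F'}$ strictly in $BV$. We find that $F$ minimizes the perimeter in $B_2$.

The density estimates give $0\in\p F$. Since $n\le7$, the boundary $\p F$ is smooth \cite{G}, so $F$ is $\eps_0/4$-flat in some $B_{2t}$ with $t\le1/2$. By the density estimates and the $L^1$ convergence, $E_i$ is $\eps_0$-flat in $B_t$ for large $i$. This proves the claim.

In (a) we may assume that $r$ is large and $r\le\rho\lfloor R/4\rfloor$, since otherwise the statement is empty for large $C$. Proposition \ref{class} at scale $\lfloor R/4\rfloor$ and the claim show that $E$ is $\eps_0$-flat in a ball about $x_0$ of radius at least $\rho\lfloor R/4\rfloor$. Theorem \ref{main} now gives (a).

For (b), take $R$ large in (a). Then $E$ is $Cr^{-\alpha}$-flat in $B_r(x_0)$ in a direction $\nu_r$, for all $r\ge\max\{R_*,|x_0|\}$. Comparing the scales $r$ and $2r$ gives $|\nu_r-\nu_{2r}|\le Cr^{-\alpha}$. So along dyadic radii $\nu_r$ converges to some $\nu$, with $|\nu_r-\nu|\le Cr^{-\alpha}$, and (b) follows.
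\end{proof}

\subsection{Anchored surfaces}
By analogy with \cite{NP}, we call $\nu$ a {\it direction of curvature} if there are $\xi\in\R^n$ and $c_\nu>0$ such that $\xi\cdot\nu=\sigma(\nu)$ and
\begin{equation}\label{dc}
\sigma(p)-\xi\cdot p\ge c_\nu(|p|-p\cdot\nu)\qquad\text{for all }p.
\end{equation}
Elliptic directions have this property by \eqref{curv}. In every medium, so does each direction that minimizes $\sigma$ on the sphere: take $\xi=\sigma(\nu)\nu$ and $c_\nu=\lambda$.

\begin{thm}\label{height}
Let $\nu$ be a direction of curvature and let $R\ge R_*$ be an integer. If $E$ attains the infimum in \eqref{cell}, then $\p E\subset\{|x\cdot\nu|\le CR^{1-\alpha}\}$, with $C$ depending on $c_\nu$ and on the universal constants.
\end{thm}

\begin{proof}
We rescale by $R$, take $\nu=e_n$, and use the notation of the proof of Theorem \ref{rate}. By that theorem,
\begin{equation}\label{near}
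\F_R(E,\overline B_1)\le|B_1'|\sigma(\nu)+C\sqrt\delta.
\end{equation}
Note that \eqref{dc} implies $|\xi|\le1$. From \eqref{c1}, \eqref{c2} and \eqref{dc} we get
$$\int_V(|\nabla v|+\p_nv)\le C\sqrt\delta.$$
By \eqref{tilt}, $\int_V|\nabla'v|\le C\delta^{1/4}$. The function $v-\chi_{H_\nu}^\delta$ has compact support in $V$, and its gradient in $x'$ is $\nabla'v$. Integrating along horizontal lines, and using that $E$ has bounded perimeter in $B_2$, we obtain
\begin{equation}\label{L1}
|E\triangle H_\nu|\le C\delta^{1/4}.
\end{equation}

Let $x\in\p E$ with $x_n=d>0$. The sets $E\setminus B_t(x)$, $t<d$, are admissible, and they are the only competitors needed for the lower density estimate. Hence $|E\cap B_d(x)|\ge cd^n$. By \eqref{L1},
$$d\le C\delta^{1/(4n)}=CR^{-1/(80n^2)}\le CR^{-\alpha}.$$
Points below the hyperplane are treated in the same way, using the complement of $E$.
\end{proof}

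\subsection{Minimal cuts}
Give the edges of $\Z^n$, $n\ge3$, i.i.d.\ capacities $t_e\in[\lambda,1]$. For $A\subset\Z^n$, let $T_R(A)$ be the total capacity of the edges that have an endpoint in $\overline B_R$ and join $A$ to its complement. Let $T_R(\nu)$ be the minimum of $T_R(A)$ over the sets $A$ that agree with $H_\nu\cap\Z^n$ outside $\overline B_R$.

\begin{thm}
There are a norm $\sigma$ and a random variable $R_*$, with $\mathbb P(R_*>t)\le Ce^{-c\sqrt t}$, such that for all integers $R\ge R_*$ and all $\nu$,
$$\Big|\frac{T_R(\nu)}{|B_R'|}-\sigma(\nu)\Big|\le CR^{-\frac1{40n}}.$$
If $\nu$ is a direction of curvature of $\sigma$, every optimal cut lies within distance $CR^{1-\alpha}$ of $\p H_\nu$, where now $C$ depends also on $c_\nu$.
\end{thm}

\begin{proof}
Let $Q_x$ be the open unit cube centered at $x\in\Z^n$. For an edge $e=xy$, let $e^*$ be the open common face of $Q_x$ and $Q_y$. Set $f=t_e|p|$ on $e^*$ and $f=2n|p|$ elsewhere. Then $f/(2n)$ is a medium. Let $\sigma$ be $2n$ times its effective norm, and increase its $R_*$ by $n$.

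Given an admissible $A$, let $E$ be the union of the cubes $Q_x$, $x\in A$, inside $B_{R+n}$, and $H_\nu$ outside. Beyond $B_{R+\sqrt n}$ the two sets differ only within distance $\sqrt n$ of $\p H_\nu$. So
\begin{equation}\label{toE}
\F(E,\overline B_{R+n})\le T_R(A)+CR^{n-2}.
\end{equation}

Conversely, let $E=H_\nu$ outside $\overline B_{R-n}$, and let $\bar u(x)$ be the mean of $u=\chi_E$ on $Q_x$. For $e=xy$,
$$t_e|\bar u(x)-\bar u(y)|\le t_e|Du|(e^*)+|Du|(Q_x)+|Du|(Q_y).$$
We sum over the edges with an endpoint in $\overline B_R$; each cube appears at most $2n$ times. We then reset $\bar u$ to $\chi_{H_\nu}$ outside $\overline B_R$, which affects $O(R^{n-2})$ of these edges. The discrete coarea formula gives
$$T_R(\nu)\le\F(E,\overline B_{R-n})+CR^{n-2}.$$
The rate now follows from Theorem \ref{rate} at the radii $R\pm n$.

Let $A$ be optimal. The set $E$ in \eqref{toE}, rescaled by $R+n$, satisfies \eqref{near}. This is all that was used to prove \eqref{L1}. Hence $A$ and $H_\nu\cap\Z^n$ differ in at most $CR^{n-1/(80n)}$ points.

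Let $x\in A$ with $x\cdot\nu=d>0$, and let $N_j$ be the number of points of $A$ in the box $x+[-j,j]^n$. For $j<d/\sqrt n$ we may remove these points from $A$. Optimality and the lattice isoperimetric inequality give
$$N_j^{(n-1)/n}\le C(N_{j+1}-N_j),\qquad N_0=1.$$
Thus $N_j\ge cj^n$ in this range, and so $d\le CR^{1-\alpha}$. The same argument applies to the complement of $A$.
\end{proof}

\end{document}
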